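# Schubert varieties degenerate to Stanley–Reisner schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Schubert variety, in every finite Lie type and every projective embedding given by a dominant weight, has a torus-equivariant Gröbner degeneration to a Stanley–Reisner scheme. One choice of coordinates and term order serves for all Schubert, Richardson and projected Richardson varieties at once, in any characteristic. This was known for minuscule embeddings and, by a theorem of Knutson, for affine patches on Schubert varieties. The simplicial complexes that arise are homology balls, which gives a global version of the Graham/Willems formula. The proof degenerates the standard Frobenius splitting itself, by an induction governed by the highest short root.

---

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$, with maximal torus $T$, opposite Borel subgroups $B,B_-$ and Weyl group $W$. In $G/B$ we have the Schubert varieties $X^v:=\overline{BvB}/B$ and $X_w:=\overline{B_-wB}/B$, and the **Richardson varieties** $X_w\cap X^v$.

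Write $L_\lambda$ for the line bundle whose sections are the functions with $f(gb)=\lambda(b)f(g)$, and put $A_\lambda:=H^0(G/B,L_\lambda)$. A dominant weight $\lambda$ gives a map
$$\pi_\lambda:G/B\to G/P_\lambda\subseteq\mathbb P(A_\lambda^*).$$
The images of Richardson varieties are the **projected Richardson varieties**. They include the Schubert and Richardson varieties of $G/P_\lambda$. For closed $Z\subseteq G/B$, let $R(Z,\lambda)$ be the homogeneous coordinate ring of $\pi_\lambda(Z)$.

Our principal result, theorem 2, says that in a suitable weight basis of $A_\lambda$ and a suitable term order, all projected Richardson varieties have squarefree initial ideals. It follows from theorem 1, a statement about Frobenius splittings. Theorem 3 extends it to Bott–Samelson varieties, and theorem 4 describes the resulting complexes.

We use two standard facts, valid in all characteristics [BK, §§3.1–3.2]. Let $\mathcal O_u\subseteq(G/B)^2$ be the closure of the $G$-orbit of $(B,uB)$, and let
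$$X^{v,u}:=\{(F',F)\in\mathcal O_u : F'\in X^v\}.$$

* **(S1)** Schubert varieties are normal, and $A_\mu\otimes A_\lambda\to A_{\mu+\lambda}$ is onto for dominant $\mu,\lambda$.
* **(S2)** The restriction $A_\mu\otimes A_\lambda\to H^0(X^{v,u},L_\mu\boxtimes L_\lambda)$ is onto for dominant $\mu,\lambda$.

Until theorem 2, the field has characteristic $p>0$.

## 1. Algebra: monotone splittings

Our rings $R$ are graded $k$-algebras with a $T$-action, generated by finitely many elements of degree $1$. A **splitting** is an additive map $\phi:R\to R$ with $\phi(1)=1$ and $\phi(f^pg)=f\phi(g)$. We require it to take $R_{pn}$ into $R_n$ and to kill the other degrees. An ideal $I$ is **compatible** if $\phi(I)\subseteq I$. Compatible ideals are radical, and their sums and intersections are compatible.

Call $(R,\phi)$ **monotone** if there are weight vectors $x_1,\dots,x_N$ spanning $R_1$, and a term order on the formal monomials in them, such that
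$$\phi(m)\in\operatorname{span}\{\text{monomials } n : n^p\le m\}\qquad\text{for every monomial }m.$$
Monotonicity passes to quotients by compatible $T$-stable homogeneous ideals. It also passes to tensor products, if monomials are compared one factor at a time.

**Lemma 1.** *If $(R,\phi)$ is monotone and $I$ is a compatible homogeneous ideal, then the kernel of $k[x_1,\dots,x_N]\to R/I$ has a squarefree initial ideal.*

*Proof.* Suppose $m^p$ lies in the initial ideal. Then modulo $I$ it is a combination of smaller monomials. Applying $\phi$ writes $m$, modulo $I$, as a combination of monomials $n$ with $n^p<m^p$, that is, with $n<m$. So $m$ lies in the initial ideal, which is therefore radical. ∎

We may always take the $x_i$ to be a basis of $R_1$. Indeed, each monomial is a combination of standard monomials no larger than itself, so the nonstandard variables can be discarded.

Now assign an integer **level** to each $x_i$, and let $\mathcal F^j\subseteq R$ be the span of the monomials of total level at least $j$. The classes $\bar x_i$, each taken at its own level, generate $\operatorname{gr}R=\bigoplus\mathcal F^j/\mathcal F^{j+1}$. If
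$$\phi(\mathcal F^j)\subseteq\mathcal F^{\lceil j/p\rceil}\quad\text{for all }j,\tag{$*$}$$
then $\phi$ induces a splitting $\bar\phi$ of $\operatorname{gr}R$, which takes level $pj$ to level $j$ and kills the other levels.

**Lemma 2.** *If $(*)$ holds and $\bar\phi$ is monotone with generators $\bar x_i$, then $\phi$ is monotone with generators $x_i$.*

*Proof.* Compare monomials first by degree, then by level, with higher level counting as smaller. Break ties by the order given for $\bar\phi$.

Let $m$ have level $j$. Every monomial $n$ of the appropriate degree and of level greater than $j/p$ has $n^p<m$. If $p\nmid j$, then $\phi(m)$ is a combination of such monomials. If $p\mid j$, then modulo such monomials, $\phi(m)$ is a combination of monomials $n$ of level $j/p$ with $n^p\le m$ in the tie-breaking order. ∎

**Lemma 3.** *Suppose $(R,\phi)$ is monotone, its grading refines to an $\mathbb N^r$-grading respected by $\phi$, and the multidegree of each $x_i$ is a unit vector. Then the diagonal subring $\bigoplus_nR_{(n,\dots,n)}$ is monotone.*

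*Proof.* The subring is generated by the products $z_{\mathbf i}$ of one variable from each of the $r$ groups. Call a monomial in the $z_{\mathbf i}$ *sorted* if its index tuples form a chain in the componentwise order. Each $x$-monomial of diagonal multidegree is the image of exactly one sorted monomial.

Compare $z$-monomials by their images. Break ties by the reverse lexicographic order attached to a linear extension of the componentwise order. Then $z_{\mathbf i}z_{\mathbf j}>z_{\mathbf i\wedge\mathbf j}z_{\mathbf i\vee\mathbf j}$ for incomparable $\mathbf i,\mathbf j$, so a sorted monomial is the least one with its image.

If $m$ has image $\bar m$, then $\phi(m)$ is a combination of sorted monomials $n$ whose images satisfy $\bar n^p\le\bar m$. Since $n^p$ is also sorted, $n^p\le m$. ∎

## 2. Geometry: pulling flags apart

We recall the following from [BK, chapter 1]. On a normal variety, a Frobenius splitting is given by a section of $\omega^{1-p}$ over the smooth locus. This section vanishes to order exactly $p-1$ along each compatibly split prime divisor. If the section is $\sigma^{p-1}$, the zero locus of $\sigma$ is compatibly split. Unions, intersections and components of compatibly split subsets are compatibly split. Finally, a splitting induces maps $H^0(L^p)\to H^0(L)$, and hence splittings of multigraded section rings.

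Let $a,b\in A_\rho$ be highest and lowest weight vectors, with $b(1)=1$. They vanish on the $B$-stable and the $B_-$-stable divisors respectively. Up to a scalar, which we suppress, $(ab)^{p-1}$ gives the **standard splitting** $\phi$ of $G/B$. It is compatible with all Richardson varieties [BK, theorem 2.3.1]. When $Z$ is a union of these, $R(Z,\lambda)$ will always carry $\phi$.

Define $c\in A_\rho\otimes A_\rho$ by $c(g,g')=a(g^{-1}g')$. It vanishes on the divisors among the $\mathcal O_u$. It is $G$-invariant and $c(1,\cdot)=a$, so
$$c=b\otimes a+(\text{terms of weights }(\nu,-\nu)\text{ with }\nu>-\rho).$$
On $(G/B)^r$ consider the anticanonical section
$$\sigma_r:=a(F_1)\,c(F_1,F_2)\cdots c(F_{r-1},F_r)\,b(F_r),$$
and let $\Phi_r$ be the operator given by $\sigma_r^{p-1}$.

Give a tensor of weights $(\nu_1,\dots,\nu_r)$ the level $\sum_i(r-i)\langle\nu_i,2\rho^\vee\rangle$. Then $\sigma_r$ is $(ab)^{\otimes r}$, of level $0$, plus terms of positive level. The correspondence between sections and operators is equivariant, so
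$$\Phi_r=\phi^{\otimes r}+\sum_{e>0}\Phi^{(e)},\qquad \Phi^{(e)}\text{ taking level }j\text{ to level }(j+e)/p.\tag{$**$}$$

This has three consequences.

* The constant $\Phi_r(1)$ equals $1$, so $\Phi_r$ is a splitting.
* $\Phi_r$ is compatible with all the conditions $F_1\in X^v$, $(F_i,F_{i+1})\in\mathcal O_u$ and $F_r\in X_w$. Those of codimension one are components of the zero locus of $\sigma_r$. The others follow, since a Schubert variety of codimension at least two is a component of the intersection of two larger ones.
* $\Phi_2(1\otimes f)=1\otimes\phi(f)$. In particular, $\Phi_2$ restricts to $\phi$ on the diagonal $\mathcal O_1$.

**Proposition 1.** *Let $Z_1,\dots,Z_r\subseteq G/B$ be closed and $B$-stable, with each $R(Z_i,\lambda_i)$ monotone. Let $I$ be a multigraded, $T$-stable, $\Phi_r$-compatible ideal of $S:=\bigotimes_iR(G/B,\lambda_i)$ that contains the ideal of each $Z_i$. Then $(S/I,\Phi_r)$ is monotone, using the generators of the rings $R(Z_i,\lambda_i)$.*

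*Proof.* Filter $S/I$ by level. By $(**)$, condition $(*)$ holds, and the induced splitting of $\operatorname{gr}(S/I)$ comes from $\phi^{\otimes r}$. The ideals of the $Z_i$ are homogeneous for the level. Hence $\operatorname{gr}(S/I)$ is a quotient of the monotone ring $\bigotimes_iR(Z_i,\lambda_i)$, compatibly with the splittings. Apply lemma 2. ∎

**Corollary 1.** *Let $Z$ be closed and $B$-stable. If $R(Z,\mu)$ and $R(Z,\nu)$ are monotone, so is $R(Z,\mu+\nu)$.*

*Proof.* Apply proposition 1 to the ideal of the diagonal copy $\mathcal O_1\cap(Z\times G/B)$ of $Z$. By (S1), the diagonal subring of the quotient is $R(Z,\mu+\nu)$, and $\Phi_2$ acts on it as $\phi$. Apply lemma 3. ∎

## 3. Root systems: removing one parabolic orbit

Corollary 1 leaves the fundamental weights. The classical approach cuts a Schubert variety by its extremal coordinate, but that section vanishes with multiplicities, as large as $6$ in type $E_8$. We cut instead by a section of a different line bundle, and allow the weight to change.

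In this section $G$ is simple. Let $\theta$ be the highest short root (all roots count as short in simply-laced types), and put $Q:=P_\theta$. The $Q$-orbits on $G/B$ are indexed by the short roots:
$$S_\eta^\circ:=QvB/B,\qquad \eta=v^{-1}\theta.$$
The closure $S_\eta$ is a Schubert variety. Each orbit $S^\circ_{\eta'}$ in the boundary $\partial S_\eta:=S_\eta\setminus S_\eta^\circ$ has $\eta'>\eta$ in the root order.

**Lemma 4.** *Unless $-\eta$ is a simple root, $L_{-\eta}|_{S_\eta}$ has a $T$-eigensection $h_\eta$ whose divisor is $\partial S_\eta$, with all multiplicities equal to $1$.*

*Proof.* Let $v_\theta\in A_\theta^*$ be a highest weight vector. For $g\in\overline{QvB}$, let $h_\eta(g)$ be the coefficient of weight $\eta$ in $g^{-1}v_\theta$. This vector lies in the Demazure module with lowest weight $\eta$, so $h_\eta$ is a section of $L_{-\eta}$.

As a function, $h_\eta$ is the pullback of the extremal coordinate on $\overline{Bv^{-1}Q}/Q$ along the smooth map $g\mapsto g^{-1}Q$. By Chevalley's formula it vanishes exactly on the boundary, and its order along a boundary divisor $S_{r_\beta\eta}$ is $|\langle\eta,\beta^\vee\rangle|$. As $\eta$ is short, this is $1$ unless $\beta=\pm\eta$.

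It remains to see when $S_\beta$ is a divisor in $S_{-\beta}$, for a short positive root $\beta$. Any short root can be raised to $\theta$ by simple reflections, each of which lowers the orbit dimension by one. Each step raises the height by one, except the step from a negative simple root to its opposite, which raises it by two. Hence
$$\dim S_{-\beta}-\dim S_\beta=2\operatorname{ht}(\beta)-1,$$
which equals $1$ only for simple $\beta$. ∎

The excluded case is handled by introducing a second flag.

**Lemma 5.** *Let $\lambda$ be the fundamental weight of a simple root $\alpha$, let $P=P_\lambda$, and let $O\ne QP/P$ be a $Q$-orbit in $G/P$. There are a dominant weight $\mu$, a normal variety $X=X^{v,u}$ with $X^v$ stable under $Q$, and a $T$-eigensection $h$ of $L_{-\mu}\boxtimes L_\lambda$ on $X$, such that:*

1. *the map $q:X\to G/P$, $(F',F)\mapsto\pi_\lambda(F)$, has image $\overline O$;*
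2. *the divisor of $h$ is reduced and compatibly split by $\Phi_2$, and its support is $q^{-1}(\overline O\setminus O)$.*

*Proof.* The orbits $S^\circ_\eta$ lying over $O$ are indexed by one $W_P$-orbit of short roots. Let $\eta$ be its highest element. Then $\langle\eta,\gamma^\vee\rangle\ge0$ for every simple root $\gamma\ne\alpha$.

*Case 1: $\eta\neq-\alpha$.* Here $\langle\eta,\alpha^\vee\rangle\ge-1$, so $\mu:=\lambda+\eta$ is dominant. Also $-\eta$ is not simple. Let $X$ be the diagonal copy of $S_\eta$, on which $L_{-\mu}\boxtimes L_\lambda=L_{-\eta}$, and let $h:=h_\eta$. The orbits in $\partial S_\eta$ have indices higher than $\eta$, so none of them lies over $O$. The divisor is a union of diagonal Schubert varieties, hence is compatibly split.

*Case 2: $\eta=-\alpha$.* Let $\mu:=\lambda$ and
$$X:=\{(F',F)\in\mathcal O_{r_\alpha}:F'\in S_\alpha\}.$$
This is a $\mathbb P^1$-bundle over $S_\alpha$, so it is normal. Let $v_\lambda\in A_\lambda^*$ be a highest weight vector. For $(gB,g'B)\in\mathcal O_{r_\alpha}$, the vector $g^{-1}g'v_\lambda$ involves only the weights $\lambda$ and $\lambda-\alpha$. Its coefficient $\zeta$ of weight $\lambda-\alpha$ is a section of $L_{\alpha-\lambda}\boxtimes L_\lambda$, whose divisor is the reduced diagonal. Put
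$$h:=h_\alpha(F')\,\zeta(F',F).$$
This is a section of $L_{-\lambda}\boxtimes L_\lambda$. Its divisor is the reduced union of $\{F=F'\}$ and $\{F'\in\partial S_\alpha\}$, and both pieces are compatibly split.

Write $S_\alpha^\circ=QyB/B$. Then $y\alpha=\theta>0$, so $QyBr_\alpha B=Qyr_\alpha B$. Thus $F\in S^\circ_{-\alpha}$ wherever $h\ne0$. Where $h=0$, the orbit of $F$ is indexed by a positive root, because $r_\alpha$ permutes the positive roots other than $\alpha$. All roots in $W_P\cdot(-\alpha)$ are negative, so these points do not lie over $O$.

In both cases $X$ is irreducible, projective and $Q$-stable, and $q^{-1}(O)$ is dense in it. So $q(X)=\overline O$. ∎

Write $N(Z,\lambda):=\dim R(Z,\lambda)_1$.

**Proposition 2.** *In the setting of lemma 5, let $Y\subseteq G/P$ be a closed $Q$-stable set in which $O$ is open. Let $Z,Z''\subseteq G/B$ be the preimages of $Y$ and $Y'':=Y\setminus O$, and let $Z':=X^v$. Then*
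$$N(Z,\lambda)=N(Z',\mu)+N(Z'',\lambda).$$
*If $R(Z',\mu)$ and $R(Z'',\lambda)$ are monotone, so is $R(Z,\lambda)$.*

*Proof.* Let $R:=R(Z,\lambda)$, let $K\subseteq R$ be the ideal of $Y''$, and let $S:=\bigoplus_{j,l\ge0}A_{j\mu}\otimes A_{l\lambda}$.

*A map $\psi:S\to R$.* On $S_{0,l}$, let $\psi$ be restriction. For $g\in S_{j,l}$ with $j\ge1$, we claim there is a unique $\psi(g)\in K_{j+l}$ with
$$q^*\psi(g)=h^jg.$$
Uniqueness holds because $Y=\overline O\cup Y''$. For existence, $h^jg$ is a section of $L_0\boxtimes L_{(j+l)\lambda}$, so by (S2) it equals $q^*f$ for some $f\in A_{(j+l)\lambda}$. This $f$ vanishes on $\overline O\cap Y''$. The sum of the ideals of $\overline O$ and $Y''$ is compatible, hence radical, so it contains $f$. We can therefore make $f$ vanish on $Y''$ without changing it on $\overline O$.

By uniqueness, $\psi$ is a ring homomorphism and takes bihomogeneous weight vectors to weight vectors.

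*The filtration.* Let $\mathcal F^j:=\psi(\bigoplus_{i\ge j}S_{i,*})$. By (S2) again,
$$\mathcal F^jR_n=\{f\in K_n: h^j\text{ divides }q^*f\}\qquad(1\le j\le n),$$
while $\mathcal F^jR_n=0$ for $j>n$. Since $X$ is normal and the divisor of $h$ is reduced, $\mathcal F^1=K$. In degree one this gives $K_1\cong R(Z',\mu)_1$, which proves the formula for $N(Z,\lambda)$.

The map $\psi$ induces a bigraded surjection $S\to\operatorname{gr}R$. Its kernel $I$ is $T$-stable. It contains the ideal of $Z'$ in the first factor, which $\psi$ kills. It also contains the ideal of $Z''$ in the second factor, which $\psi$ maps into $\mathcal F^1$.

*The splittings.* The ideal $K$ is compatible, and $q^*\circ\phi=\Phi_2\circ q^*$. If $j=pi+e$ with $1\le e\le p$, then
$$\Phi_2(h^jg)=h^i\,\Phi_2(h^eg)$$
is divisible by $h^{i+1}$, because the divisor of $h$ is compatibly split. This proves $(*)$. Moreover $\Phi_2(h^{pj}g)=h^j\Phi_2(g)$, so $\phi(\psi(g))=\psi(\Phi_2(g))$ for $g\in S_{pj,pl}$.

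Hence $I$ is $\Phi_2$-compatible and $(\operatorname{gr}R,\bar\phi)\cong(S/I,\Phi_2)$. By proposition 1 this ring is monotone, with generators of bidegrees $(1,0)$ and $(0,1)$. Lift them to $R$ using $\psi$, with levels $1$ and $0$. Their classes generate $\operatorname{gr}R$, and $\mathcal F$ is finite in each degree, so these levels define $\mathcal F$. Lemma 2 applies. ∎

## 4. From #1–#3 to the degeneration

Before the principal theorem we review what was known.

Hodge's straightening law degenerates Grassmannians and their Schubert varieties, in the Plücker embedding, to Stanley–Reisner schemes [Ho, DEP]. Seshadri's standard monomial theory does the same for all minuscule embeddings [Se], and Knutson, Lam and Speyer extended that case to projected Richardson varieties [KLS, §7]. Tableaux give such a degeneration for flag manifolds of type A [MS, chapter 14].

For general $G$ and $\lambda$, the known limits are toric varieties or unions of them [Ca, Ch, CFL]. To degenerate those further one would need compatible unimodular triangulations. In [Ch] the polytopes are lecture hall simplices, and the existence of unimodular triangulations for these is itself a conjecture [HOT]. Knutson [K1] pointed out how little was known about Stanley–Reisner limits, and solved the local problem in all types by degenerating Kazhdan–Lusztig varieties to subword complexes. We now solve the global problem.

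**Theorem 1.** *In characteristic $p$, the standard splitting of $R(G/B,\lambda)$ is monotone for every $G$ and every dominant $\lambda$.*

*Proof.* We use induction on the rank. For $\lambda=0$ the ring is $k[x]$, which is monotone. By corollary 1 it suffices to treat fundamental weights, so we may assume that $G$ is simple.

We show that $R(Z,\lambda)$ is monotone for every nonempty closed $Q$-stable $Z\subseteq G/B$ and every dominant $\lambda$. This is by a second induction, on $N(Z,\lambda)$.

If $\lambda=\mu+\nu$ with $\mu,\nu$ dominant, then $N(Z,\mu)\le N(Z,\lambda)$. To see this, multiply by a section of $L_\nu$ that is nonzero at the base point, which lies on every component of $Z$. So for each value of $N$, corollary 1 again reduces us to fundamental $\lambda$. Put $P=P_\lambda$ and $Y=\pi_\lambda(Z)$.

Suppose $Y=QP/P$. Then $R(Z,\lambda)=R(Q/B,\lambda)$, and $Q/B$ is the flag manifold of a group of smaller rank. By (S2), our ring is the full section ring of $L_\lambda$ on $Q/B$. The induced splitting is compatible with the Richardson divisors of $Q/B$. Their sum is anticanonical, so this determines the splitting, which must be the standard one. The first induction applies.

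Otherwise $Y$ contains an open orbit $O\ne QP/P$. In proposition 2, both $Z'$ and $Z''$ are nonempty and $Q$-stable. So $N(Z',\mu)$ and $N(Z'',\lambda)$ are positive, and each is less than $N(Z,\lambda)$. The second induction and proposition 2 finish the proof. ∎

**Theorem 2.** *Let $k$ have any characteristic, and let $\lambda$ be dominant. There are a basis $x_1,\dots,x_N$ of $A_\lambda$ consisting of weight vectors, and a term order, such that every union $Y$ of projected Richardson varieties in $G/P_\lambda$ has a squarefree initial ideal.*

*Thus $Y$ degenerates flatly and $T$-equivariantly, inside $\mathbb P(A_\lambda^*)$, to the Stanley–Reisner scheme of a simplicial complex $\Delta(Y)$ on $\{1,\dots,N\}$. The assignment $Y\mapsto\Delta(Y)$ preserves unions and intersections.*

*Proof.* In characteristic $p$ the ideal of $Y$ is compatible, so theorem 1 and lemma 1 give squarefreeness.

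For characteristic $0$, observe that the proof of theorem 1 is a finite construction. The generators are built by choosing weight bases, taking products, and applying $\psi$ in degree one. The term order depends only on their weights and on the sequence of steps. All of this can be done over $\mathbb Q$. Indeed (S1) and (S2) hold there, and the radicality used to define $\psi$ follows from its truth modulo large primes.

For all but finitely many $p$, these choices reduce to valid choices in characteristic $p$. For all but finitely many $p$, a Gröbner basis of the ideal of $Y$ also reduces to a Gröbner basis of the corresponding ideal in characteristic $p$, with the same leading terms. So the initial ideal over $\mathbb Q$ is squarefree. Discarding the variables that are nonstandard for $G/P_\lambda$ leaves a basis.

Finally, let $I,J$ be the ideals of two such unions. The ideals $\operatorname{in}(I\cap J)$ and $\operatorname{in}I\cap\operatorname{in}J$ have the same radical, so they are equal. Comparing Hilbert functions gives $\operatorname{in}(I+J)=\operatorname{in}I+\operatorname{in}J$. This is radical, so $I+J$ is the ideal of the intersection. ∎

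**Example.** For the adjoint variety of $E_8$, in Bourbaki's numbering, there are five $Q$-orbits. Removing four of them splits the coordinates as
$$248=1+57+133+56+1.$$
The successive weights $\mu$ are $0,\omega_8,\omega_1,\omega_7$. Only the second step uses case 2 of lemma 5.

The same argument handles configurations of several flags.

**Theorem 3.** *In any characteristic, let $\lambda_1,\dots,\lambda_r$ be dominant, and consider the reduced subscheme*
$$\{(F_1,\dots,F_r): F_1\in X^v,\ (F_i,F_{i+1})\in\mathcal O_{u_i},\ F_r\in X_w\}\subseteq(G/B)^r.$$
*Its image in $\prod_i\mathbb P(A_{\lambda_i}^*)$ has a squarefree initial ideal in suitable weight coordinates, as does its image under the Segre embedding.*

*Proof.* In characteristic $p$, combine theorem 1 with proposition 1 and lemmas 3 and 1. Pass to characteristic $0$ as above. ∎

This covers Bott–Samelson varieties, brick varieties and the orbit closures $\mathcal O_u$. Taking every $u_i=1$ and the $\lambda_i$ fundamental, it covers the Plücker ideal of $G/B$ and of each Richardson variety.

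## 5. Combinatorics: homology balls

For a projected Richardson variety $\Pi$, let $\partial\Pi$ be the union of the projected Richardson varieties properly contained in it.

**Theorem 4.** *Let $\Pi$ have dimension $d\ge1$, and let $\Delta:=\Delta(\Pi)$ and $\Gamma:=\Delta(\partial\Pi)$ be the complexes constructed above. Then $\Delta$ is a homology $d$-ball over $k$ with boundary $\Gamma$. That is, $\Gamma$ is a homology $(d-1)$-sphere, and the link in $\Delta$ of a face $F$ is acyclic if $F\in\Gamma$ and has the homology of a $(d-|F|)$-sphere otherwise.*

*Proof.* The complexes and their Betti numbers in characteristic $0$ agree with those in large characteristic, so we work in characteristic $p$. Let $R$ be the homogeneous coordinate ring of $\Pi$, and let $I\subseteq R$ be the ideal of $\partial\Pi$.

By [KLS, §§4–5] and [BL, proposition 1]:

* $\Pi$ is normal and Cohen–Macaulay, and $\partial\Pi$ is an anticanonical divisor;
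* for $n\ge0$, we have $R_n=H^0(\Pi,\mathcal O(n))$, and the higher cohomology vanishes.

For $n<0$, the cohomology below degree $d$ vanishes because $\Pi$ is split and Cohen–Macaulay [BK, §1.2]. So $R$ is normal and Cohen–Macaulay, with graded canonical module $I$. A squarefree initial ideal has the same depth as the original ideal [CV], so $k[\Delta]$ is Cohen–Macaulay.

*The total space.* Choose integer levels that represent the term order in each degree up to a large bound. Then $\operatorname{gr}R=k[\Delta]$, and $\operatorname{gr}I$ is the ideal $I_\Gamma$ spanned by the monomials whose support is not in $\Gamma$. Condition $(*)$ need only be checked on monomials with all exponents less than $p$, so it follows from monotonicity. Form
$$\mathcal R:=\bigoplus_{j\in\mathbb Z}\mathcal F^jt^{-j}\subseteq R[t^{\pm1}].$$
We have $\mathcal R[t^{-1}]=R[t^{\pm1}]$, and $\mathcal R/t\mathcal R=k[\Delta]$ is reduced and Cohen–Macaulay. So $\mathcal R$ is normal and Cohen–Macaulay. Put $\phi(ft^{-j}):=\phi(f)t^{-j/p}$ when $p\mid j$, and $0$ otherwise. By $(*)$, this splits $\mathcal R$ compatibly with $t\mathcal R$.

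*Its canonical class.* Let $E\subseteq\operatorname{Spec}\mathcal R$ be the closure of the divisor defined by $I[t^{\pm1}]$. On $\Pi$ the divisor of the splitting is exactly $(p-1)\partial\Pi$, since $\partial\Pi$ is compatible and anticanonical. On $\operatorname{Spec}\mathcal R$ it is therefore $(p-1)(E+\operatorname{div}t)$. Hence $(p-1)(K_{\mathcal R}+E)\sim0$.

The class $K_{\mathcal R}+E$ is trivial where $t\ne0$, so it is represented by a divisor $V$ supported on $t=0$. Then $(p-1)V$ is the divisor of a unit of $R[t^{\pm1}]$, that is, a multiple of $\operatorname{div}t$. As $\operatorname{div}t$ is reduced, $V$ is itself such a multiple. So $K_{\mathcal R}\sim-E$, and reducing modulo $t$ gives
$$\omega_{k[\Delta]}\cong I_\Gamma.$$

*The fine grading.* The module $\operatorname{Hom}(\omega_{k[\Delta]},I_\Gamma)$ is $\mathbb Z^N$-graded and free of rank one. So we can choose the isomorphism to be homogeneous, of some degree $(e_1,\dots,e_N)$. Both modules have the $\mathbb Z$-graded Hilbert series of $I$, so $\sum e_i=0$.

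Suppose $e_i>0$. The canonical module lives in degrees in $\mathbb N^N$, so $x_i$ divides every monomial of $I_\Gamma$. Then $i$ lies in every facet of $\Delta$, so every degree of $\omega_{k[\Delta]}$ has $i$th coordinate at least $1$. It follows that $x_i^2$ divides every monomial of $I_\Gamma$, which is absurd. Hence all $e_i=0$.

By Hochster's formula, the dimension of $\omega_{k[\Delta]}$ in the squarefree degree $F$ is the top reduced Betti number of the link of $F$. By Reisner's criterion, the lower ones vanish [BH, chapter 5]. This proves the statement about links. Finally, $k[\Gamma]=k[\Delta]/\omega_{k[\Delta]}$ is Gorenstein with $a$-invariant $0$, so $\Gamma$ is a homology sphere. ∎

**Corollary 2.** *The monomials of degree $n$ supported on faces of $\Delta$ form a basis of $H^0(\Pi,\mathcal O(n))$, and the degree of $\Pi$ is the number of facets of $\Delta$. If $x_i$ has weight $\nu_i$, then*
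$$\sum_{n\ge0}\operatorname{ch}H^0(\Pi,\mathcal O(n))\,z^n=\sum_{F\in\Delta\setminus\Gamma}(-1)^{d+1-|F|}\prod_{i\in F}\frac1{1-ze^{\nu_i}}.$$

*Proof.* The first two statements follow from theorem 2. The third is the reciprocity between the finely graded Hilbert series of $k[\Delta]$ and of its canonical module $I_\Gamma$. ∎

For Schubert varieties, this computes the dual Demazure characters of all multiples of $\lambda$ from a single complex. It is a sum over interior faces, like the Graham/Willems formula in the form derived in [K1].

One can also localize. The extremal coordinate $x_v$ at a $T$-fixed point $v\in\Pi$ belongs to our basis up to scale, since its weight has multiplicity one. Inverting it in the family degenerates the patch $\Pi\cap\{x_v\ne0\}$ to the affine Stanley–Reisner scheme of the link of that vertex. So theorem 2 recovers the existence of Stanley–Reisner degenerations of Schubert patches, though not the description by subword complexes in [K1].

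We have not shown that $\Delta(\Pi)$ is shellable or homeomorphic to a ball, and we make no claim that the initial ideals are quadratic. The proof uses the highest short root essentially, so it does not apply to general Kac–Moody groups.

## 6. Acknowledgements

The problem, and the plan of degenerating in stages, come from [K1]. Deducing squarefree initial ideals from a splitting that respects a term order is Knutson's idea [K2], developed further in [KV]. The splitting $\Phi_2$ is of the kind constructed in [BK, §2.3]. Proposition 1 is a form of Brion's degeneration of the diagonal [Br, BL], and the sorting in lemma 3 is Hibi's [Hi].

## References

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, revised edition, Cambridge University Press, 1998.

[BK] M. Brion, S. Kumar, *Frobenius splitting methods in geometry and representation theory*, Progr. Math. 231, Birkhäuser, 2005.

[BL] M. Brion, V. Lakshmibai, A geometric approach to standard monomial theory, *Represent. Theory* 7 (2003).

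[Br] M. Brion, Positivity in the Grothendieck group of complex flag varieties, *J. Algebra* 258 (2002).

[Ca] P. Caldero, Toric degenerations of Schubert varieties, *Transform. Groups* 7 (2002).

[CFL] R. Chirivì, X. Fang, P. Littelmann, Seshadri stratifications and standard monomial theory, *Invent. Math.* 234 (2023).

[Ch] R. Chirivì, LS algebras and application to Schubert varieties, *Transform. Groups* 5 (2000).

[CV] A. Conca, M. Varbaro, Square-free Gröbner degenerations, *Invent. Math.* 221 (2020).

[DEP] C. De Concini, D. Eisenbud, C. Procesi, *Hodge algebras*, Astérisque 91 (1982).

[Hi] T. Hibi, Distributive lattices, affine semigroup rings and algebras with straightening laws, *Adv. Stud. Pure Math.* 11 (1987).

[Ho] W. V. D. Hodge, Some enumerative results in the theory of forms, *Proc. Cambridge Philos. Soc.* 39 (1943).

[HOT] T. Hibi, M. Olsen, A. Tsuchiya, Gorenstein properties and integer decomposition properties of lecture hall polytopes, *Mosc. Math. J.* 18 (2018).

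[K1] A. Knutson, Schubert patches degenerate to subword complexes, *Transform. Groups* 13 (2008).

[K2] A. Knutson, Frobenius splitting, point-counting, and degeneration, arXiv:0911.4941.

[KLS] A. Knutson, T. Lam, D. Speyer, Projections of Richardson varieties, *J. Reine Angew. Math.* 687 (2014).

[KV] M. Koley, M. Varbaro, Gröbner deformation and $F$-singularities, arXiv:2107.12116.

[MS] E. Miller, B. Sturmfels, *Combinatorial commutative algebra*, Graduate Texts in Math. 227, Springer, 2005.

[Se] C. S. Seshadri, Geometry of $G/P$, I: Theory of standard monomials for minuscule representations, in *C. P. Ramanujam: a tribute*, Springer, 1978.
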